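\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Chiral superconductors and parity-preserving noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove the conjecture of Chen and Grover that weak parity-preserving noise cannot turn a $p+ip$ superconductor into a mixture of short-range entangled states, and we show that strong noise brings it close to such a mixture. Both results come from an unsharp measurement of the positions of the quasiparticles.
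\end{abstract}

\section{Introduction}

A mixed state of a quantum lattice system is regarded as trivial if it is a mixture of pure states, each prepared by a shallow circuit \cite{H,CG2}. One would like to know how much noise a topological ground state can absorb before it becomes trivial. For models with commuting local syndromes there are rigorous answers. They rest on symmetries inherited by every component of a mixture \cite{LCW}, and on error correction; see \cite{RGK} for variants of the toric code and \cite{KM} for non-Abelian codes. Chiral states do not come with such syndromes. In this note we treat the basic chiral state, the $p+ip$ superconductor.

The question was raised by Chen and Grover \cite{CG}. They gave evidence that noise which changes the fermion parity makes this state trivial. For noise bilinear in the fermions, a field theory on the doubled Hilbert space led them to predict a transition at a positive rate, and to the following conjecture: {\it under weak parity-preserving noise, the $p+ip$ superconductor is not a mixture of non-chiral states.} Following their usage, we take ``non-chiral'' to mean prepared by a shallow parity-preserving circuit. For strong noise they expected the natural decomposition to consist of cat-like states. A related transition in Kitaev's spin liquid is studied in \cite{WYJ}. We know of no earlier proof of a positive threshold of this kind for a chiral state.

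We prove the conjecture for translation-invariant free-fermion superconductors with odd Chern number, and for every sufficiently weak local noise that preserves parity. On a torus of side $L$, the noisy state is asymptotically perfectly distinguishable from all mixtures of states prepared by circuits of range $o(L)$. This remains true if the circuits start from arbitrarily entangled bosonic states. For strong bilinear noise we prove the opposite: up to a vanishing error, the state is a mixture of states of polylogarithmic depth, and no cat-like states are needed.

The measurement used in both proofs is described in Section \ref{sec-meas}. Section \ref{sec-rigid} shows that trivial states fail every local test of its outcome, and Section \ref{sec-weak} constructs a test which the weakly noisy state passes. Strong noise is the subject of Section \ref{sec-strong}. The main theorem is stated in Section \ref{sec-main} and related to symmetry breaking in Section \ref{sec-interpret}. Section \ref{sec-disc} lists what remains open.

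\section{Fermionic preliminaries}\label{sec-prelim}

Let $\Lambda=(\Z/L\Z)^2$, where $L$ is large and even, and let $d$ be the $\ell^\infty$ distance on $\Lambda$. Each site carries $n$ fermionic modes, or equivalently $2n$ Majorana operators. We index these by $X=\Lambda\times\{1,\dots,2n\}$, so that
$$\gamma_x^*=\gamma_x,\qquad \gamma_x\gamma_y+\gamma_y\gamma_x=2\delta_{xy}.$$
Distances, balls $B(x,r)$ and supports always refer to the underlying sites. The {\it parity} operator $\Theta$ is proportional to the product of all the $\gamma_x$. An operator is {\it even} if it commutes with $\Theta$. An even operator commutes with every operator whose support is disjoint from its own. We use the same letter for a unit vector and its density matrix. The positive constants $C,c$ may change from line to line. They depend only on the Hamiltonian and on the locality parameter $\kappa$ of Section \ref{sec-weak}.

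Fix a real antisymmetric, translation-invariant matrix of finite range on $\Z^2\times\{1,\dots,2n\}$, whose Fourier symbol $A(k)$ is invertible for every momentum $k$. Let $A$ be its periodization to $X$. The Hamiltonian
$$H=\frac i4\sum_{x,y}A_{xy}\gamma_x\gamma_y$$
has a unique ground state $\Omega$. It obeys Wick's rule with
$$\langle\Omega,\gamma_x\gamma_y\Omega\rangle=2P_{xy},$$
where $P$ is the projector onto the positive spectrum of $iA$. Note that $P+\overline P=1$. We assume throughout that
\begin{equation}\label{eq-odd}
\prod_{k\in\{0,\pi\}^2}\Pf A(k)<0 .
\end{equation}
This says that the Chern number is odd \cite{GSTD}. We use only the form \eqref{eq-odd}.

\begin{exam}
The standard $p+ip$ superconductor has $n=1$, dispersion $\xi(k)=-2t(\cos k_1+\cos k_2)-\mu$ and pairing $\Delta(\sin k_1+i\sin k_2)$, with $\Delta\ne0$ and $0<|\mu|<4|t|$. At the four points in \eqref{eq-odd} the pairing vanishes and $\Pf A(k)$ is a fixed multiple of $\xi(k)$. The product of the four values of $\xi$ is $\mu^2(\mu^2-16t^2)<0$.
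\end{exam}

A {\it cut} is a vertical line separating two adjacent columns of $\Lambda$. Changing the signs of the entries of $A$ which reach across a cut gives antiperiodic boundary conditions. Denote the resulting objects by $\widetilde A,\widetilde P,\widetilde\Omega$. Both $P$ and $\widetilde P$ are periodizations of one kernel on $\Z^2$, the latter with alternating signs. This kernel decays exponentially because its symbol is real analytic. Hence
\begin{equation}\label{eq-decay}
|P_{xy}|+|\widetilde P_{xy}|\le Ce^{-c\,d(x,y)},\qquad
|\widetilde P_{xy}-\varepsilon_{xy}P_{xy}|\le Ce^{-cL}.
\end{equation}
In the second inequality $d(x,y)\le L/4$, and $\varepsilon_{xy}$ is $-1$ or $1$ according as the short segment from $x$ to $y$ crosses the cut or not.

The next fact goes back to Read and Green \cite{RG}.

\begin{lemma}\label{lem-parity}
The states $\Omega$ and $\widetilde\Omega$ have opposite parities.
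\end{lemma}

\begin{proof}
Up to a sign independent of $A$, the parity of the ground state is the sign of $\Pf A$, see \cite{K1}. Let $A_0$ be an invertible real antisymmetric matrix which acts within each site, in the same way at all sites. It is not affected by the cut.

The Fourier transform splits $\R^X$ into orthogonal subspaces labelled by pairs $\{k,-k\}$ of allowed momenta. They are invariant under $A$ and $A_0$, so $\Pf A/\Pf A_0$ is the product of the corresponding ratios on these subspaces. The same holds for $\widetilde A$, with antiperiodic momenta.

If $k\neq-k$, the subspace is $\C^{2n}$, and $A$ acts on it as the anti-Hermitian matrix $A(k)$. The signature of $iA(k)$ does not depend on $k$, and it equals $(n,n)$ at $k=0$. So $A(k)$ is joined to $A_0$ through invertible anti-Hermitian matrices, and the ratio is positive. As $L$ is even, all four solutions of $k=-k$ are periodic momenta, and none is antiperiodic. By \eqref{eq-odd}, $\Pf A/\Pf A_0<0<\Pf\widetilde A/\Pf A_0$.
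\end{proof}

A {\it circuit of range $D$} is a finite sequence of layers, where the $t$-th layer consists of even unitary gates on disjoint sets of diameter at most $d_t$, and $\sum_t d_t\le D$. Conjugation by such a circuit enlarges supports by at most $D$.

\begin{defin}\label{def-trivial}
Let $\cT_D$ be the convex hull of the states obtained from occupation number basis vectors by circuits of range $D$.

The larger convex set $\cB_D$ is defined in the same way, with two relaxations. First, each site may carry any finite number of auxiliary qudits and auxiliary fermions. They are discarded at the end, when the auxiliary fermions are required to be in their vacuum. Second, the initial state may be any pure state in which every site has a definite fermion parity.
\end{defin}

Thus the qudits may start in a cat state, or in any topologically ordered state. For a set $\mathcal S$ of states we put $\dist(\rho,\mathcal S)=\inf_{\sigma\in\mathcal S}\frac12\|\rho-\sigma\|_1$.

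\section{Locating the quasiparticles}\label{sec-meas}

Add a {\it pointer} fermion $a_x$ for every $x\in X$, anticommuting with the system and initially in the vacuum $|0\rangle$. For $v\in\C^X$ put $\beta(v)=\sum_x(v(x)a_x^*+\overline{v(x)}a_x)$. Set
$$v_x=\sqrt2\,P\delta_x,\qquad \beta_x=\beta(v_x).$$
Then
\begin{equation}\label{eq-gram}
\langle0|\beta_x\beta_y|0\rangle=\langle v_x,v_y\rangle=2P_{xy},\qquad \beta_x\beta_y+\beta_y\beta_x=2\delta_{xy}.
\end{equation}
Therefore the even unitaries
$$u_x=\exp\Big(\frac\pi4\gamma_x\beta_x\Big)=\frac{1+\gamma_x\beta_x}{\sqrt2}$$
commute with each other. Their product $W$ satisfies
\begin{equation}\label{eq-swap}
W^*\gamma_xW=\beta_x,\qquad W^*\beta_xW=-\gamma_x.
\end{equation}
This is a form of the familiar fact that a free-fermion state stacked with its conjugate is trivial.

Our measurement consists in applying $W$ and reading off the set $s\subset X$ of occupied pointers. On states with one quasiparticle it is the positive operator valued measure $x\mapsto P1_xP$, where $1_x$ is the projector onto $\delta_x$. These operators do not commute, and $W$ provides a Naimark dilation in which they do.

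\begin{lemma}\label{lem-meas}
{\rm(a)} Whatever the initial state of the system, its state after $W$ is $\Omega$.

{\rm(b)} If the initial state has a definite parity, then $|s|$ is even when this parity is that of $\Omega$, and odd otherwise.

{\rm(c)} If the initial state is $\Omega$, then $s=\emptyset$.
\end{lemma}

\begin{proof}
By \eqref{eq-swap}, the final expectation of a monomial in the $\gamma_x$ is the vacuum expectation of the same monomial in the $\beta_x$. Now \eqref{eq-gram} and Wick's rule give (a). Part (b) follows since $W$ preserves the total parity.

For (c), note that the $v_x$ form a real basis of the range of $P$. Pointer modes orthogonal to this range commute with $W$ and stay empty. The number operator of the other modes is a quadratic polynomial in the $\beta_x$. By \eqref{eq-swap} the final two-point function of the $\beta_x$ is $2P$, as in the vacuum. So the expectation of this number operator is zero.
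\end{proof}

The same construction applied to $\widetilde P$ gives a unitary $\widetilde W$, for which the lemma holds with $\widetilde\Omega$ in place of $\Omega$.

Let $v_x^{(r)}$ be the restriction of $v_x$ to $B(x,r)$, and let $u_x^{(r)}=\exp(\frac\pi4\gamma_x\beta(v_x^{(r)}))$. Since $\|\beta(v)\|=\|v\|$, inequality \eqref{eq-decay} gives
\begin{equation}\label{eq-trunc}
\|u_x-u_x^{(r)}\|\le Ce^{-cr}.
\end{equation}
Gates supported in the balls $B(x,r)$, one for each $x\in X$, can be sorted into $O(r^2)$ layers. Applied in this order they form a circuit of range $O(r^3)$.

\begin{lemma}\label{lem-local}
Let $f$ be an even operator supported in $B\subset\Lambda$, with $\|f\|\le1$. For every $r\ge 1$ there is an even operator $f'$, supported within distance $r$ of $B$, such that $\|f'\|\le1$ and $\|W^*fW-f'\|\le C|B|e^{-cr}$.
\end{lemma}

\begin{proof}
By \eqref{eq-trunc}, $\|[u_x,f]\|\le Ce^{-c\,d(x,B)}$. Since the $u_x$ commute, we may drop those with $d(x,B)>r/2$ at a total cost $C|B|e^{-cr}$. Replace each of the remaining $O(|B|r^2)$ factors by $u_x^{(r/2)}$.
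\end{proof}

\section{Rigidity of parity tests}\label{sec-rigid}

A {\it parity test of radius $\ell$} is a map $\Phi$ from subsets of $X$ to subsets of $X$ with two properties:
\begin{itemize}
\item[(i)] $|\Phi(s)|\equiv|s|\pmod 2$;
\item[(ii)] whether $x\in\Phi(s)$ is determined by $s\cap B(x,\ell)$.
\end{itemize}
The outcome $s$ {\it passes} the test if $\Phi(s)=\emptyset$. Thus a test is a way of certifying locally that $|s|$ is even.

\begin{thm}\label{thm-rigid}
In any state from $\cB_D$, the probability of passing a parity test of radius $\ell$ is at most
$$C\,\frac{D+\ell+\log^3L}{L}.$$
\end{thm}

\begin{exam}
The state $\Omega$ passes the test $\Phi(s)=s$ with certainty. By Lemma \ref{lem-meas}(a) and \eqref{eq-trunc}, it can be prepared up to a small error by a circuit of range $O(\log^3L)$, if one discards the pointers. So the condition on auxiliary fermions in Definition \ref{def-trivial} cannot be dropped.
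\end{exam}

The proof inserts a flux into the preparing circuit, a standard device in the theory of invertible phases. For a related argument about the pure $p+ip$ state, based on gauging the parity, see \cite{E}.

\medskip
\noindent{\bf Proof of Theorem \ref{thm-rigid}:}
We may assume that $D+\ell+\log^3L$ is a small fraction of $L$. By convexity it suffices to consider a state prepared by a single circuit $U$. We may assume that its parity is that of $\Omega$, since otherwise $|s|$ is odd and the test always fails.

Take $r=\lceil C\log L\rceil$ with $C$ large, and let $W^\circ$ be the circuit formed by the gates $u_x^{(r)}$. Then $\|W-W^\circ\|\le1/L$, and $W^\circ U$ has range $R=D+O(\log^3L)$. Let $\mu$ be the law of $s$ when $W^\circ$ is used in place of $W$. It suffices to bound $\mu(\Phi=\emptyset)$.

Fix a cut. If a gate of $W^\circ U$ straddles the cut, conjugate it by the fermion parity of the part of its support lying to the right of the cut. Leave the other gates unchanged. Let $\widetilde\mu$ be the law of $s$ for this {\it twisted} circuit, with the same initial state. We need three observations.

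First, $\widetilde\mu$ does not depend on the position of the cut. Indeed, since the gates are even, moving the cut past one column conjugates every gate by the total fermion parity of that column. The initial state is an eigenvector of this operator, and all occupation numbers commute with it.

Second, an observable supported farther than $R$ from the cut evolves in the same way under the two circuits. So $\mu$ and $\widetilde\mu$ agree on events determined by the pointers farther than $R$ from the cut.

Third,
\begin{equation}\label{eq-twistfails}
\widetilde\mu(\Phi=\emptyset)\le2/L.
\end{equation}
To see this, apply the first two observations to the occupation number of a single auxiliary fermion, with the cut far away from it. They show that the twisted version of $U$ still leaves all auxiliary fermions in the vacuum. As it is even, it leaves the system with the same parity as $U$ does, namely that of $\Omega$. By Lemma \ref{lem-parity} this is opposite to the parity of $\widetilde\Omega$. By \eqref{eq-decay}, the twisted version of $W^\circ$ is within $1/L$ of $\widetilde W$. If $\widetilde W$ were used, $|s|$ would be odd by Lemma \ref{lem-meas}(b), and so $\Phi(s)\neq\emptyset$. This proves \eqref{eq-twistfails}.

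Now let $w=2\lceil R+\ell\rceil+4$, and choose $m=\lfloor L/w\rfloor$ disjoint vertical strips, each consisting of $w$ columns. Given such a strip $I$, place the cut in its middle. The event $\Phi(s)\subset I$ is determined by pointers farther than $R$ from the cut. Hence
$$\widetilde\mu(\Phi\subset I)=\mu(\Phi\subset I)\ge\mu(\Phi=\emptyset).$$
By \eqref{eq-twistfails}, each of the $m$ disjoint events $\emptyset\ne\Phi\subset I$ has $\widetilde\mu$-probability at least $\mu(\Phi=\emptyset)-2/L$. Therefore $\mu(\Phi=\emptyset)\le1/m+2/L$.
\qed

\section{The effect of weak noise}\label{sec-weak}

Fix $\kappa\geq 1$. A {\it local parity-preserving noise} $\cN$ is a composition of at most $\kappa$ layers of quantum channels, which we again call gates. The Kraus operators of each gate are even and are supported in a set of diameter at most $\kappa$. Within a layer these sets are disjoint. The noise has {\it strength $\eta$} if each gate moves every state by at most $\eta$ in the trace norm. Coherent errors are allowed, and translation invariance is not required. This class is closed under deleting gates.

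\begin{exam}\label{ex-bilinear}
Fix a translation-invariant graph with vertex set $X$, whose edges join Majorana operators at equal or adjacent sites. Assume that the edges inside each site connect its $2n$ vertices, and that any two adjacent sites are joined by an edge. For an edge $e=\{x,y\}$ put $g_e=i\gamma_x\gamma_y$. The {\it bilinear noise} $\cN_p$, $0\le p\le1/2$, is the composition of the commuting channels
$$\rho\mapsto(1-p)\rho+p\,g_e\rho g_e .$$
It has strength $2p$. This is the type of noise considered in \cite{CG}.
\end{exam}

\begin{lemma}\label{lem-mix}
Let $\mu$ be the law of $s$ in the state $\cN(\Omega)$. Let $E,E'$ be events determined by the pointers in $B,B'\subset\Lambda$ respectively.

{\rm(a)} Deleting from $\cN$ any gates at distance at least $r$ from $B$ changes $\mu(E)$ by at most $C|B|e^{-cr}$.

{\rm(b)} If $d(B,B')\ge r$, then $|\mu(E\cap E')-\mu(E)\mu(E')|\le C(|B|+|B'|)e^{-cr}$.
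\end{lemma}

\begin{proof}
We may assume that $r\ge10\kappa^2$. By Lemma \ref{lem-meas}(a), $\Omega$ can be prepared from the vacuum by a copy $W'$ of $W$ that uses a second set of pointers. So $\mu$ arises from the vacuum by applying $W'$, $\cN$ and $W$.

Pull the indicator of $E$ back through these three steps. In the first and the last use Lemma \ref{lem-local} with radius $r/10$. Up to an error $C|B|e^{-cr}$, we get an even operator supported within $r/5+\kappa^2<r/2$ of $B$. It does not involve the deleted gates, which proves (a).

The dual of $\cN$ is multiplicative on even operators with supports more than $3\kappa^2$ apart. So, up to the error in (b), the pull-back of the indicator of $E\cap E'$ is the product of the operators obtained from $E$ and $E'$. These have disjoint supports, and their vacuum expectation factorizes.
\end{proof}

Our test is a clustering decoder in the spirit of G\'acs \cite{G} and Bravyi--Haah \cite{BH}. Such a decoder is used in \cite{RGK} to prove non-triviality of noisy stabilizer states. Those analyses start from a classical random set of errors. Here even a single error produces quasiparticles at all distances, and we shall argue with Lemma \ref{lem-mix} and parity alone.

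Put $\ell_j=20^j\ell_0$, where $\ell_0\ge\kappa$ will be chosen below, and $s_0=s$. Call a non-empty set $T\subset s_j$ {\it removable} if
$$|T|\text{ is even},\qquad \operatorname{diam}T\le\ell_j,\qquad d(T,s_j\setminus T)>\ell_j.$$
Two removable sets which meet are equal. Let $s_{j+1}$ be $s_j$ with all its removable sets deleted. Whether $x\in s_{j+1}$ is determined by $s_j\cap B(x,2\ell_j)$. Since $2\sum_{i<j}\ell_i\le\ell_j/8$, the map $s\mapsto s_j$ is a parity test of radius $\ell_j/8$.

\begin{prop}\label{prop-weak}
There are $\ell_0$ and $\eta_0>0$, independent of $L$, such that for every noise $\cN$ of strength $\eta_0$, every $x\in X$ and every $j\ge 0$,
$$\mu(x\in s_j)\le2^{-2^j}.$$
\end{prop}

\begin{proof}
Let $q_j$ be the supremum of $\mu(x\in s_j)$ over $L$, over $x$ and over all noises of strength $\eta$. We claim that
\begin{equation}\label{eq-rec}
q_{j+1}\le C_1\ell_j^2q_j^2+C_1e^{-c_1\ell_j},
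\end{equation}
with $C_1\ge1$ and $c_1>0$ independent of $j$, $\ell_0$ and $\eta$.

The event $x\in s_{j+1}$ is determined in $B(x,\frac52\ell_j)$. By Lemma \ref{lem-mix}(a) we may delete all gates farther than $4\ell_j$ from $x$, at a cost $C\ell_j^2e^{-c\ell_j}$. Assume that this has been done.

The noise preserves parity, so $|s|$ and $|s_j|$ are even. If $s_j$ is non-empty and contained in $B(x,\ell_j/2)$, it is itself removable. Thus $x\in s_{j+1}$ implies that $x,y\in s_j$ for some $y$ with $d(x,y)>\ell_j/2$. We sum over $y$ in two ranges.

Suppose that $d(x,y)\le6\ell_j$. The events $x\in s_j$ and $y\in s_j$ are determined in balls of radius $\ell_j/8$ which are at least $\ell_j/4$ apart. By Lemma \ref{lem-mix}(b), both occur with probability at most $q_j^2+C\ell_j^2e^{-c\ell_j}$. There are $O(\ell_j^2)$ such $y$.

Suppose that $d(x,y)>6\ell_j$. All remaining gates lie in $B(x,5\ell_j)$, hence at distance at least $d(x,y)/6$ from $y$. Deleting them and using Lemma \ref{lem-meas}(c), we get $\mu(y\in s)\le Ce^{-c\,d(x,y)}$. As $s_j\subset s$, these $y$ contribute at most $Ce^{-c\ell_j}$ in total. This proves \eqref{eq-rec}.

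Put $z_j=400C_1\ell_j^2q_j$. Then \eqref{eq-rec} reads
$$z_{j+1}\le z_j^2+(400C_1\ell_j)^2e^{-c_1\ell_j}.$$
Choose $\ell_0$ so large that the last term is at most $2^{-2-2^{j+1}}$ for all $j$.

To estimate $q_0$, delete the gates farther than $r$ from $x$, and then remove the remaining $O(r^2)$ gates one at a time. By Lemmas \ref{lem-mix}(a) and \ref{lem-meas}(c), $q_0\le Ce^{-cr}+Cr^2\eta$. Choosing first $r$ and then $\eta=\eta_0$, we achieve $z_0\le1/4$. By induction $q_j\le z_j\le2^{-1-2^j}$.
\end{proof}

\section{The effect of strong noise}\label{sec-strong}

We turn to the bilinear noise with $p$ close to $1/2$. It will erase most of the system, and we shall use the erased modes as pointers for the others.

Two remarks are needed. First, $\cT_D$ is invariant under conjugation by Majorana monomials. Indeed, a monomial permutes the occupation number basis up to phases, and it conjugates an even gate to an even gate with the same support.

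Second, we use the following theorem of Deuschel and Pisztora \cite{DP} on independent site percolation in $\Z^2$. {\it For every $\delta\in(0,1/2)$ there are $\pi_0<1$ and $c>0$ with the following property. If sites are good with probability at least $\pi_0$ and $M$ is large, then with probability at least $1-e^{-cM}$ an $M\times M$ square contains a connected set of more than $(1-\delta)M^2$ good sites.} We take $\delta=1/40$.

\begin{prop}\label{prop-strong}
There is $p_1<1/2$ such that for $p_1\le p\le1/2$ and $D\ge C\log^6L$,
$$\dist(\cN_p(\Omega),\cT_D)\le Ce^{-c\log^2L}.$$
\end{prop}

\begin{proof}
{\it Step 1: percolation.} Declare each edge open with probability $2p$, independently, and let $\omega$ be the set of open edges. Then $\cN_p=\mathbb E\,\cD_\omega$, where $\cD_\omega$ is the composition of the channels $\rho\mapsto\frac12(\rho+g_e\rho g_e)$ over $e\in\omega$. The channel $\cD_\omega$ fixes the monomial $\gamma_S=\prod_{x\in S}\gamma_x$ if $S$ is a union of open clusters, and annihilates it otherwise. It preserves $\cT_D$.

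Call a site good if all edges inside it, and all edges joining it to its right and upper neighbours, are open. Sites are good independently, with a probability which tends to $1$ as $p\to1/2$. Choose $p_1$ so that this probability is at least $\pi_0$, and put $M=\lceil\log^2L\rceil$.

Outside an event of probability $L^2e^{-cM}$, every $M\times M$ square contains a connected set of more than $(1-\delta)M^2$ good sites. For two squares differing by a unit shift these sets must intersect. So they all lie in a single cluster $\cC$ of good sites. Fix such an $\omega$. Let $G\subset X$ consist of the indices at the sites of $\cC$, and let $Y=X\setminus G$. The set $G$ lies in one open cluster.

\medskip
{\it Step 2: only the marginal on $Y$ matters.} Expand a state $\rho$ in Majorana monomials, and let $\rho_Y$ be the sum of the terms with $S\subset Y$. If $\rho$ has parity $\theta$, then $\rho=\theta\Theta\rho$, so the sum of the terms with $S\supset G$ is $\theta\Theta\rho_Y$. All other terms are annihilated by $\cD_\omega$. Thus $\cD_\omega(\rho)=\cD_\omega((1+\theta\Theta)\rho_Y)$. For two states of the same parity we get
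\begin{equation}\label{eq-marg}
\|\cD_\omega(\rho)-\cD_\omega(\rho')\|_1\le2\|\rho_Y-\rho'_Y\|_1 .
\end{equation}
Here $\|\rho_Y-\rho_Y'\|_1$ is the norm distance between the restrictions of the two states to the algebra generated by $\gamma_y$, $y\in Y$.

\medskip
{\it Step 3: a shallow state with the right marginal.} Partition $\Lambda$ into rectangles $Q$ with sides between $M$ and $2M$. Let $E_Q$ be the complex span of the restrictions $1_Qv_y^{(M)}$, $y\in Y$. Only those $y$ within distance $M$ of $Q$ contribute. This neighbourhood is covered by $16$ squares of side $M$, so
$$\dim E_Q\le 32n\delta M^2\le n(1-\delta)M^2\le n|Q\cap\cC|.$$
Hence there is a linear isometry $\iota_Q$ from $E_Q$ into the one-particle space of the system's own modes on $Q\cap\cC$. Put
$$w_y=\sum_Q\iota_Q\big(1_Qv_y^{(M)}\big),\qquad y\in Y.$$
The $w_y$ have the same Gram matrix as the $v_y^{(M)}$, and $w_y$ is supported in $\cC\cap B(y,3M)$. Let $b(w)$ be the sum of the system's creation and annihilation operators for the mode $w$. Define
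$$\tau=\prod_{y\in Y}\exp\Big(\frac\pi4\gamma_y\,b(w_y)\Big)|\mathrm{vac}\rangle ,$$
with the factors sorted into $O(M^2)$ layers. Then $\tau\in\cT_D$ for $D\geq CM^3$.

Compare $\tau$ with $\tau'=\prod_{y\in Y}u_y^{(M)}(|\mathrm{vac}\rangle\otimes|0\rangle)$, where the factors are in the same order. The $b(w_y)$, like the $\beta(v_y^{(M)})$, act on modes disjoint from $Y$ and initially empty. Expanding the exponentials and using Wick's rule, we see that the marginal on $Y$ depends on these operators only through the Gram matrix. So $\tau$ and $\tau'$ have the same marginal on $Y$.

By \eqref{eq-trunc}, $\tau'$ is within $CL^2e^{-cM}$ of $\prod_{y\in Y}u_y(|\mathrm{vac}\rangle\otimes|0\rangle)$. The marginal of the latter state on $Y$ is exactly that of $\Omega$, as in the proof of Lemma \ref{lem-meas}(a).

If the parity of $\tau$ differs from that of $\Omega$, replace $\tau$ by $\gamma_z\tau$ for some $z\in G$. This keeps it in $\cT_D$ and does not change its marginal on $Y$. Now \eqref{eq-marg} shows that $\cD_\omega(\Omega)$ is within $CL^2e^{-cM}$ of $\cD_\omega(\tau)\in\cT_D$. It remains to average over $\omega$.
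\end{proof}

The gates in this proof are exponentials of quadratic operators on $O(M^2)$ sites. Decomposing them into rotations of neighbouring modes gives nearest-neighbour circuits of polylogarithmic depth.

\section{The main theorem}\label{sec-main}

We can now put the pieces together. Recall that $\Omega$ is the ground state of a gapped, translation-invariant quadratic Hamiltonian of finite range satisfying \eqref{eq-odd}, on a periodic torus of even side $L$.

\begin{thm}\label{thm-main}
{\rm(a)} For every $\kappa$ there is $\eta_0>0$ such that every local parity-preserving noise $\cN$ of strength $\eta_0$ satisfies
$$\dist(\cN(\Omega),\cB_D)\ge1-C\,\frac{D+\log^5L}{L}\qquad\text{for all }D.$$

{\rm(b)} For the bilinear noise there are $0<p_0<p_1<1/2$ such that, as $L\to\infty$,
$$\dist(\cN_p(\Omega),\cT_D)\to
\begin{cases}
1&\text{if } p\le p_0\text{ and }D=o(L),\\
0&\text{if } p\ge p_1\text{ and }D\ge C\log^6L.
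\end{cases}$$
\end{thm}

The condition $D=o(L)$ is of the right order, since a single gate of range $L/2$ prepares any pure state of definite parity.

\medskip
\noindent{\bf Proof of Theorem \ref{thm-main}:}
Let $J$ be the least integer with $2^J\ge3\log_2L$. Then $\ell_J\le C\log^5L$, because $\log_220<5$. By Proposition \ref{prop-weak}, the state $\cN(\Omega)$ fails the test $s\mapsto s_J$ with probability at most $|X|L^{-3}=2n/L$. By Theorem \ref{thm-rigid}, a state from $\cB_D$ passes it with probability at most $C(D+\log^5L)/L$. The trace distance between two states is at least the difference of their probabilities of passing, which gives (a). Part (b) follows from (a), the inclusion $\cT_D\subset\cB_D$ and Proposition \ref{prop-strong}.
\qed

\section{Interpretation: which symmetry is lost?}\label{sec-interpret}

Chen and Grover associate the transition with a spontaneous breaking of fermion parity. The total parity is sharp at every noise rate. What can be lost is the ability to detect that a fermion has been moved over a long distance. This is measured by the fidelity correlator \cite{LM}
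$$F_\rho(x,y)=F(\rho,\gamma_x\gamma_y\rho\gamma_y\gamma_x),\qquad F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1 .$$
It behaves as predicted in both regimes.

\begin{prop}
In the setting of Theorem \ref{thm-main}(a), $F_{\cN(\Omega)}(x,y)\to0$ as $d(x,y)\to\infty$, uniformly in $L$. For $p\ge p_1$ and large $L$, $F_{\cN_p(\Omega)}(x,y)\ge9/10$ for all $x,y$.
\end{prop}

\begin{proof}
Take the largest $j$ with $10\ell_j\le d(x,y)$, and let $E$ be the event $s_j\cap B(x,\ell_j)=\emptyset$. In the state $\cN(\Omega)$ it fails with probability at most $C\ell_j^2q_j$.

For the conjugated state, regard the conjugations by $\gamma_x$ and $\gamma_y$ as two more gates. They preserve supports and fix even operators supported elsewhere, so Lemma \ref{lem-mix}(a) still applies. Delete all gates farther than $4\ell_j$ from $x$, including $\gamma_y$. Now $|s_j|$ is odd, so $E$ implies that $z\in s_j$ for some $z$ with $d(x,z)>\ell_j$. For $d(x,z)\le6\ell_j$ we may also delete $\gamma_x$, and this has probability at most $q_j+C\ell_j^2e^{-c\ell_j}$. More distant $z$ are handled as in Proposition \ref{prop-weak}. Altogether $E$ has probability at most $C\ell_j^2q_j+Ce^{-c\ell_j}$ in the conjugated state. Both bounds tend to zero, and fidelity cannot decrease under a measurement. This proves the first claim.

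If $x$ and $y$ are joined by an open path, $\cD_\omega(\Omega)$ is invariant under conjugation by $\gamma_x\gamma_y$. By joint concavity of fidelity, $F_{\cN_p(\Omega)}(x,y)$ is at least the probability that both sites lie in $\cC$. By translation invariance this probability is at least $1-2\delta-o(1)$.
\end{proof}

\section{Discussion and further directions}\label{sec-disc}

\noindent{\sc One transition or two:} Bilinear noise of a larger rate is obtained from that of a smaller rate by further random monomials. So $\dist(\cN_p(\Omega),\cT_D)$ is non-increasing in $p$, and each of the two regimes in Theorem \ref{thm-main}(b) is an interval. We have not shown that these intervals have a common endpoint, nor that the fidelity correlator changes its behaviour at the same point. We also do not know whether the strong-noise decomposition can be made exact, with a bounded average depth.

\medskip
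\noindent{\sc Even Chern numbers:} Sections \ref{sec-weak} and \ref{sec-strong} do not use \eqref{eq-odd}, but Theorem \ref{thm-rigid} does. Kitaev's sixteenfold way \cite{K2} suggests that Theorem \ref{thm-main}(a) holds exactly when the Chern number is not divisible by $16$. For charge-conserving noise and circuits, every non-zero Hall conductance should survive. Neither statement is proved here.

\medskip
\noindent{\sc Interactions:} Theorem \ref{thm-main}(a) remains true for $U\Omega$, where $U$ is any circuit of bounded range. Indeed, conjugation by $U$ turns a local noise into a local noise of the same strength with a larger $\kappa$, and it maps $\cB_D$ into $\cB_{D+O(1)}$. It would be interesting to extend this to all gapped interacting deformations of $H$.

\begin{thebibliography}{99}

\bibitem{BH} S.~Bravyi, J.~Haah, {\it Quantum self-correction in the 3D cubic code model}, Phys. Rev. Lett. 111 (2013), 200501.

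\bibitem{CG} Y.-H.~Chen, T.~Grover, {\it Symmetry-enforced many-body separability transitions}, PRX Quantum 5 (2024), 030310; arXiv:2310.07286.

\bibitem{CG2} Y.-H.~Chen, T.~Grover, {\it Separability transitions in topological states induced by local decoherence}, arXiv:2309.11879.

\bibitem{DP} J.-D.~Deuschel, A.~Pisztora, {\it Surface order large deviations for high-density percolation}, Probab. Theory Related Fields 104 (1996), 467--482.

\bibitem{E} T.~D.~Ellison, D.~Lee, Z.~Li, A.~Moharramipour, Y.~Panahi, B.~Yoshida, {\it Many-body chirality of topological stabilizer states}, arXiv:2606.20472.

\bibitem{G} P.~G\'acs, {\it Reliable computation with cellular automata}, J. Comput. System Sci. 32 (1986), 15--78.

\bibitem{GSTD} P.~Ghosh, J.~D.~Sau, S.~Tewari, S.~Das Sarma, {\it Non-Abelian topological order in noncentrosymmetric superconductors with broken time-reversal symmetry}, Phys. Rev. B 82 (2010), 184525.

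\bibitem{H} M.~B.~Hastings, {\it Topological order at nonzero temperature}, Phys. Rev. Lett. 107 (2011), 210501.

\bibitem{KM} S.~W.~P.~Kim, M.~McGinley, {\it Mixed-state topological order and error-correction thresholds in non-Abelian codes: rigorous results}, arXiv:2607.21706.

\bibitem{K1} A.~Kitaev, {\it Unpaired Majorana fermions in quantum wires}, Phys.-Usp. 44 (2001), suppl., 131--136.

\bibitem{K2} A.~Kitaev, {\it Anyons in an exactly solved model and beyond}, Ann. Physics 321 (2006), 2--111.

\bibitem{LCW} L.~A.~Lessa, M.~Cheng, C.~Wang, {\it Mixed-state quantum anomaly and multipartite entanglement}, arXiv:2401.17357.

\bibitem{LM} L.~A.~Lessa, R.~Ma, J.-H.~Zhang, Z.~Bi, M.~Cheng, C.~Wang, {\it Strong-to-weak spontaneous symmetry breaking in mixed quantum states}, PRX Quantum 6 (2025), 010344.

\bibitem{RGK} T.~Rakovszky, S.~Gopalakrishnan, C.~von Keyserlingk, {\it Dressed higher-form symmetries in mixed state quantum matter}, arXiv:2611.19442.

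\bibitem{RG} N.~Read, D.~Green, {\it Paired states of fermions in two dimensions with breaking of parity and time-reversal symmetries and the fractional quantum Hall effect}, Phys. Rev. B 61 (2000), 10267--10297.

\bibitem{WYJ} Z.-Q.~Wan, H.~Yao, S.-K.~Jian, {\it Mixed-state topological transition and emergent fractionalized supersymmetry in the non-Abelian Kitaev spin liquid}, arXiv:2610.38741.

\end{thebibliography}

\end{document}
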